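\documentclass[11pt]{amsart}
\usepackage{amssymb, hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Gs}{\Gamma_{std}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{An $h$-principle for stabilized contact divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avdek introduced a stabilization of codimension $2$ contact submanifolds in dimension at least $5$ and showed that it preserves their formal class. We prove that it preserves nothing else: stabilized divisors satisfy a parametric $h$-principle in every ambient contact manifold, tight or overtwisted. In particular all stabilizations of a divisor are contact isotopic, and formally isotopic divisors become contact isotopic after one stabilization.
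\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the isotopy classification of codimension $2$ contact submanifolds $\Gamma$ of a contact manifold $(M,\xi)$ of dimension $2n+1\geq 5$. As in \cite{Av}, these are called \emph{divisors}. Contact structures are cooriented, and $M$ is connected and without boundary but need not be closed. In this introduction $\Gamma$ is closed and connected. Definitions are collected in \S\ref{Sec:Pre}.

The existence problem for divisors is solved. Casals, Pancholi, and Presas \cite{CPP} show that every formal isocontact embedding is formally isotopic to a genuine one; see also \cite{HH,La,PP}. Uniqueness fails, as was discovered by Casals and Etnyre \cite{CaEt}, with further examples in \cite{CFC,Zh}. It does hold in the complement of an overtwisted disk, by Borman, Eliashberg, and Murphy \cite{BEM} and Cardona and Presas \cite{CP}. See \cite{Et} for a survey. Avdek defined stabilizations of divisors by modifying a divisor along a loose Legendrian disk, with the following main result.

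\begin{thm}[{\cite[Theorem 1.3]{Av}}]\label{Thm:Av}
A stabilization of $\Gamma$ has the same intrinsic contact structure and the same formal isotopy class as $\Gamma$. The standard contact unknot in $(M,\xi)$ is stabilized exactly when $(M,\xi)$ is overtwisted.
\end{thm}

This leaves open how much of $\Gamma$ a stabilization remembers, and even whether two stabilizations of the same divisor are isotopic.

\subsection{Classification of stabilized divisors}

We show that the invariants in Theorem \ref{Thm:Av} are complete.

\begin{thm}\label{Thm:Main}
Let $(\Gamma,\xi_\Gamma)$ and $(M,\xi)$ have dimensions $2n-1$ and $2n+1\geq 5$. Two stabilized isocontact embeddings $(\Gamma,\xi_\Gamma)\to(M,\xi)$ are isotopic through isocontact embeddings iff they are formally isotopic. Consequently each formal isotopy class contains exactly one isotopy class of stabilized embeddings.
\end{thm}

There is no hypothesis on $\xi$, on $\xi_\Gamma$, on the normal bundle, or on the smooth knot type. By \cite{CaEt} the word ``stabilized'' cannot be removed. To our knowledge this is the first class of closed divisors in tight manifolds of dimension at least $5$ to be classified by formal data. It is the analogue for divisors of Murphy's theorem on loose Legendrians \cite{Mu}, and like that theorem it holds in families.

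\begin{thm}\label{Thm:Param}
Let $f_t:(\Gamma,\xi_\Gamma)\to(M,\xi)$, $t\in\D^k$, $k\geq 0$, be formal isocontact embeddings which are genuine for $t\in\partial\D^k$. Suppose there is an open set $O\subset M$ such that
\begin{enumerate}
\item $f_t^{-1}(O)$ is connected and independent of $t$,
\item on this set $f_t$ is genuine and independent of $t$, and
\item its image is a stabilized divisor in $O$.
\end{enumerate}
Then $f_t$ is homotopic, relative to $\partial\D^k$, to a family of genuine isocontact embeddings.
\end{thm}

\subsection{Recognizing and moving stabilized divisors}

Casals, Murphy, and Presas \cite{CMP} detect overtwistedness by the looseness of the Legendrian unknot. Stabilized divisors are detected by half of an unknot. A \emph{standard half-disk} for $\Gamma$ is one of the two halves into which $\Gamma$ cuts a small, symmetrically placed Legendrian unknot. See Definition \ref{Def:Loose}.

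\begin{thm}\label{Thm:Char}
The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is stabilized.
\item A standard half-disk for $\Gamma$ is loose in $M\setminus\Gamma$.
\item $\Gamma$ is contact isotopic to one, or equivalently to each, of its stabilizations.
\end{enumerate}
\end{thm}

\begin{cor}\label{Cor:Main}
\begin{enumerate}
\item All stabilizations of $\Gamma$ are contact isotopic. Two isocontact embeddings are formally isotopic iff their stabilizations are contact isotopic.
\item A stabilized divisor can be contact isotoped into every open set into which it can be smoothly isotoped.
\item $M\setminus\Gamma$ is overtwisted iff $M$ is overtwisted and $\Gamma$ is stabilized.
\end{enumerate}
\end{cor}

The first item is a high-dimensional counterpart of the theorem of Fuchs and Tabachnikov \cite{FT}, with a single stabilization. In the third item the ``only if'' direction was observed in \cite{Av}, using \cite{CP}. We do not settle Avdek's conjecture that the boundary of a Liouville hypersurface in a tight manifold is never stabilized.

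\subsection{Outline of the article}

Section \ref{Sec:Pre} recalls the $h$-principles we use. In \S\ref{Sec:Half} we show that Legendrians with boundary on a stabilized divisor are loose, and deduce that such a divisor absorbs further stabilizations. In \S\ref{Sec:Transport} we show that the property of a formal contactomorphism being genuine near a divisor can be carried along an isotopy of that divisor, without changing the map near a given Legendrian. The theorems above are proved in \S\ref{Sec:Proofs}.

\subsection{A remark on the method}

One anti-surgery turns $M$ into an overtwisted manifold $N$, where divisors can be moved by \cite{BEM}. To return to $M$, the isotopies must be taken off a Legendrian sphere $\Lambda\subset N$. Proving an $h$-principle for divisors by removing intersections with a Legendrian is the idea of \cite{CPP}, where there are no parameters. We cut an isotopy into slides along characteristic foliations of hypersurfaces. In each slide $\Lambda$ casts an isotropic shadow on the divisor, which plays the part of the Legendrian Whitney bridge of \cite{CPP}. When the divisor is stabilized the shadow is loose, so it can be controlled in families.

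From \cite{Av} we use only the definitions and the construction of ambient handles. In particular we do not use the assertion there that intrinsically overtwisted divisors are stabilized when $\dim M\geq 7$, and we claim no $h$-principle for those divisors. The chart in that argument lies in a product with a small disk, and we could not verify its size condition.

\section{Prerequisites}\label{Sec:Pre}

\subsection{Formal maps}

A \emph{formal isocontact embedding} $(\Gamma,\xi_\Gamma)\to(M,\xi)$ is an embedding $f$ with a homotopy $F_s$ of fiberwise injective bundle maps covering it, such that $F_0=df$, $F_1^{-1}(\xi)=\xi_\Gamma$, and $F_1$ preserves coorientations and conformal symplectic structures. If $f$ is a diffeomorphism we call it a \emph{formal contactomorphism}. For a \emph{formal isotropic embedding} we instead require $F_1$ to have isotropic image in $\xi$. A formal map is \emph{genuine} on an open set if $F_s=df$ there for all $s$. Formal maps compose, and we omit $F_s$ from the notation.

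We will need noncompact manifolds, for which the following conventions are in force. Divisors and isotropic submanifolds without boundary are properly embedded. Families are parametrized by compact manifolds, and outside of a compact set they are genuine and independent of the parameter. Homotopies and isotopies are compactly supported. A family has a property ``near $K$'' if it has it on one neighborhood of $K$. We freely use the neighborhood and isotopy extension theorems of contact geometry \cite[\S 2.5--2.6]{Ge}, with parameters.

\begin{lemma}\label{Lem:Cover}
Let $h_u:N'\to N$ be a family of formal contactomorphisms and let $S\subset N'$ be an isotropic or contact submanifold. Every homotopy of $h_u|_S$ through formal isotropic, respectively isocontact, embeddings is induced by a homotopy of $h_u$ supported near its trace. If the former ends at genuine embeddings, the latter can be made to end at maps which are genuine near $S$. This holds relative to closed sets of points and parameters near which $h_u$ is genuine and the homotopy is stationary.
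\end{lemma}

\begin{proof}
This is standard. The first claim is smooth isotopy extension together with homotopy lifting for bundle maps. Suppose then that $h|_S$ is genuine, and let $H_s$ be the bundle homotopy of $h$. The neighborhood theorem extends $h|_S$ to a contact germ $g$ inducing the same map of conformal symplectic normal bundles as $H_1$. The linear contact maps with these data form a contractible space, so we may assume $H_1=dg$ along $S$. Now $H_s$ is a path from $dh$ to $dg$ which is fixed on $TS$. By uniqueness of tubular neighborhoods it is realized by an isotopy fixing $S$ and ending with $h=g$ near $S$. This isotopy contracts the path $H_s$ near $S$. Each step works in families and relatively.
\end{proof}

\subsection{Three $h$-principles}\label{Sec:HP}

Fix a Legendrian line $\gamma\subset(\R^3,dz-p\,dq)$ with parameter $\tau$, whose front is a zigzag with horizontal cusps at $\tau=\pm1$. We require that $z$ is strictly increasing, that $p$ is a positive multiple of $\tau^2-1$, and that the front is $\{z=q\}$ outside of a compact set. For $|\tau|\leq 2$ one can take $q=\tau^3-3\tau$ and $p=(\tau^2-1)/3$. Put
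\[
L=\gamma\times\R^{n-1}\subset\R^3\times T^*\R^{n-1}=\R^{2n+1}.
\]
A \emph{loose chart} for a Legendrian is a compact set modelled on a box around the zigzag of $L$ which is large in the $T^*\R^{n-1}$ directions. A connected Legendrian with a loose chart is \emph{loose}. Loose charts contain loose charts of arbitrarily large size \cite[\S 4]{Mu}, \cite[\S 7.7]{CiEl}. Hence a loose Legendrian and its ambient manifold contain a copy of each compact piece of the pair $(\R^{2n+1},L)$. The stabilized Legendrians of \cite{EES} are loose.

In each of the following cases, a $\D^m$-family of formal embeddings, $m\geq 0$, which is genuine over $\partial\D^m$ is homotopic relative to $\partial\D^m$ to a genuine family. The target has dimension $2n+1\geq5$.
\begin{enumerate}
\item[(H1)] Isotropic embeddings of a manifold of dimension less than $n$ \cite{Gr}, \cite[\S 12.4]{EM}.
\item[(H2)] Legendrian embeddings of a connected manifold with a fixed loose chart. This means that the preimage of the chart is independent of the parameter, and that the embeddings are genuine and independent of the parameter there. See \cite[Theorem 1.3 and \S 5]{Mu}, and \cite[Theorem 2.8]{CM} for the relative form.
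\item[(H3)] Codimension $2$ isocontact embeddings into the complement of a fixed overtwisted disk in a connected manifold. The homotopy also avoids the disk. See \cite[Theorem 1.2]{BEM} and \cite[Corollary 3.5]{CP}.
\end{enumerate}
Recall how (H3) follows from \cite{BEM}. One deforms the ambient structure through almost contact structures until it is genuine near the image and the embedding is isocontact. One makes the final structure genuine relative to the image, then makes the whole deformation genuine, and applies Gray's theorem. All of this is done with parameters and relative to the overtwisted disk.

We use (H1) and (H2) in the following form.

\begin{lemma}\label{Lem:Extend}
Let $h_u:N'\to N$, $u\in\D^m$, be formal contactomorphisms which are genuine on a neighborhood $W$ of a closed set $K$. Let $S$ be an isotropic submanifold, properly embedded in $N'\setminus K$, near which $h_u$ is genuine for $u\in\partial\D^m$. Suppose that $\dim S<n$, or that $S$ is connected and has a loose chart $U\subset W\setminus K$. Then $h_u$ is homotopic, relative to $\partial\D^m$ and to a neighborhood of $K$, to a family which is genuine near $K\cup S$.
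\end{lemma}

\begin{proof}
Set $U=\emptyset$ in the first case. By contact isotopy extension there are contactomorphisms $\phi_u$ of $N$ such that $\phi_u h_u$ is independent of $u$ near $K\cup U$. The maps $\phi_uh_u|_S$ are formal isotropic embeddings into the complement of a fixed closed set, the image of $K$. They are genuine outside of a compact subset of $S$, and in the second case they have a fixed loose chart. Apply (H1) or (H2) in this complement, then Lemma \ref{Lem:Cover}, and compose with $\phi_u^{-1}$.
\end{proof}

\subsection{Ambient handles and stabilized divisors}\label{Sec:Handles}

We recall the definitions of \cite[\S 2.5, \S 3]{Av}. On $\R^n_x\times\R^n_y$ consider the Liouville form and Liouville field
\[
\beta=\tfrac32\,x\,dy+\tfrac12\,y\,dx,\qquad X=\tfrac32\,x\,\partial_x-\tfrac12\,y\,\partial_y.
\]
A critical handle is a compact neighborhood $H$ of the origin bounded by two hypersurfaces $\partial^{\pm}H$, which meet tangentially along their common boundary. The flow of $X$ enters $H$ transversely through $\partial^-H$ and leaves through $\partial^+H$. The \emph{cocore} is the disk $\U=H\cap\{y=0\}$. An \emph{ambient handle} is a contact embedding of a neighborhood of $\{w=0\}\times H$ in $(\R_w\times\R^{2n},dw+\beta)$.

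Let $\Gamma^+$ be a divisor with $\Gamma^+\cap H=\partial^+H$. The divisor $\Gamma=(\Gamma^+\setminus\partial^+H)\cup\partial^-H$ is the \emph{anti-surgery} of $\Gamma^+$ along $H$, and $\Gamma^+$ is the \emph{surgery} of $\Gamma$.

\begin{defn}[\cite{Av}]
A divisor $\Gamma\subset M$ is \emph{stabilized} if it is the anti-surgery of some $\Gamma^+$ along an ambient handle whose open cocore is loose in $M\setminus\Gamma^+$.
\end{defn}

The contact vector field with Hamiltonian $\rho w$ restricts to $\rho X$ on $\{w=0\}$. Take $\rho\geq0$ supported near $H$ and vanishing near $\Gamma^+$. We call the resulting flow a \emph{compression}. It is the identity near $\Gamma^+$, preserves $\U$, and maps $H$ into itself. If $\rho$ is positive on $H$ outside of a small forward invariant neighborhood of $\partial^+H\cup\U$, then $H$ is eventually mapped into this neighborhood. So compressions move $\Gamma$ arbitrarily close to $\Gamma^+\cup\U$.

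\section{Half-disks and stabilization}\label{Sec:Half}

In this section $M$ and $\Gamma$ may be noncompact, so that the results apply inside open sets.

\subsection{Divisor charts and half-disks}

In $(\R^{2n+1},dz-p\,dq)$ let
\[
\Gs=\{q_n=p_n=0\},\qquad \B=\{|q|,|p|,|z|\leq2\}.
\]
A \emph{divisor chart} for $\Gamma$ is a contact embedding $\varphi:\B\to M$ with $\varphi^{-1}(\Gamma)=\Gs\cap\B$.

\begin{lemma}\label{Lem:Charts}
\begin{enumerate}
\item If $\Gamma$ is connected, any two divisor charts differ by a contact isotopy of $M$ preserving $\Gamma$.
\item Let $Z$ be a Legendrian with $\partial Z\subset\Gamma$. Near a point of $\partial Z$ the pair $(\Gamma,Z)$ is contactomorphic to $(\Gs,\{p=0,\ z=0,\ q_n\geq0\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The dilations $(\lambda q,\lambda p,\lambda^2z)$ preserve $\Gs$ and shrink $\B$. So we may shrink both charts, move them to a common center, and deform the transition map to a linear one by conjugating with dilations. The resulting linear maps form the connected group $\R_{>0}\times Sp(2n-2)\times Sp(2)$. This gives a path of divisor charts. Extend it by cutting off its Hamiltonian with a function whose differential vanishes on the symplectic normal bundle of $\Gamma$.

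(2) Choose coordinates with $\Gamma=\Gs$ and $\partial Z=\{p=0,z=0,q_n=0\}$. At the origin $TZ$ is spanned by $T\partial Z$ and an inward vector in the $(q_n,p_n)$-plane. After a rotation of that plane this vector is $\partial_{q_n}$. Then $Z$ is the $1$-jet of a function on $\{q_n\geq0\}$ which vanishes to first order along $\{q_n=0\}$. Subtracting this $1$-jet fixes $\Gs$.
\end{proof}

Let $g:\R^n\to\R$ be even in $q_n$ and have $0$ as a regular value. Then
\[
L_g=\{(q,\ p=\tau\nabla g(q),\ z=\tfrac23\tau^3)\ :\ \tau^2=g(q)\}
\]
is an embedded Legendrian, and $L_g^+=L_g\cap\{q_n\geq0\}$ meets $\Gs$ exactly in its boundary. Note that $L_g$ is invariant under the involution $(q_n,p_n)\mapsto(-q_n,-p_n)$, whose fixed set is $\Gs$. By averaging Hamiltonians, an isotopy of Legendrians of this form extends to a contact isotopy which commutes with the involution and so preserves $\Gs$.

\begin{defn}\label{Def:Loose}
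A \emph{standard half-disk} for $\Gamma$ is the image of $L_g^+$, for $g=1-|q|^2$, under a divisor chart. We say that $\Gamma$ is \emph{loose in $M$} if the interior of some standard half-disk is loose in $M\setminus\Gamma$.
\end{defn}

By Lemma \ref{Lem:Charts}(1), if $\Gamma$ is connected and loose then all of its standard half-disks are loose.

\subsection{Legendrians with boundary on a loose divisor}

\begin{lemma}\label{Lem:Boundary}
Let $K\subset M$ be a closed set which, near some point of $\Gamma$, is a Legendrian $Z$ with boundary on $\Gamma$. Suppose that $\Gamma\setminus K$ is connected and is loose in $M\setminus K$. Then $Z$ has a loose chart in $M\setminus\Gamma$ which meets $K$ only in $Z$.
\end{lemma}

\begin{proof}
Write $q=(q_1,q^\perp)$. For a function $a(q_1)$ with regular zeros put $Z_a=L^+_g$, where $g=a(q_1)-|q^\perp|^2$. Let
\[
a_0=-q_1,\qquad a_D=1-(q_1-3)^2.
\]
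By Lemma \ref{Lem:Charts}(2), near the given point $(\Gamma,K)$ is modelled on $(\Gs,Z_{a_0})$ near the origin. This model is invariant under the contact dilations
\[
(q_1,q^\perp,p_1,p^\perp,z)\mapsto(\lambda^2q_1,\lambda q^\perp,\lambda p_1,\lambda^2p^\perp,\lambda^3z).
\]
So we can fix a chart in which $(\Gamma,K)$ agrees with as large a compact part of the model as we wish. In it, $Z_{a_D}$ is a standard half-disk whose divisor chart misses $K$. Hence $Z_{a_D}$ has a loose chart $U\subset M\setminus(\Gamma\cup K)$.

For small $\eta>0$ let $a_\eta$ equal $a_0$ for $q_1\leq-\eta$ and $a_D$ for $q_1\geq2+\eta$, and satisfy $0<a_\eta\leq3\eta$ and $|a_\eta'|\leq3$ in between. Join $a_0$ to $a_\eta$ through functions with a single regular zero, equal to $a_0$ for $q_1\leq-1$ and negative for $q_1\geq5$. These can be taken $C^1$-bounded on $[-1,5]$ independently of $\eta$. We obtain a contact isotopy preserving $\Gamma$ which takes $Z_{a_0}$ to $Z_{a_\eta}$. It is supported in a compact set independent of $\eta$, which we may assume to lie in our chart.

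The Legendrian $Z_{a_\eta}$ differs from $Z_{a_0}\cup Z_{a_D}$ only within distance $O(\sqrt\eta)$ of a segment of the $q_1$-axis, and this segment lies in $\Gamma$. Since $U$ is compact and misses $\Gamma$, for small $\eta$ it meets the image of $K$ exactly in $U\cap Z_{a_D}$. Pull $U$ back by the isotopy.
\end{proof}

\subsection{Push-offs of loose Legendrians}

The next lemma is a variation on the proof in \cite{CMP} that anti-surgery on a loose sphere is overtwisted.

\begin{lemma}\label{Lem:Pushoff}
Let $\U\subset M$ be a connected loose Legendrian, and let $Y_\lambda\subset M\setminus\U$, $\lambda>0$, be connected Legendrians. Suppose that
\begin{enumerate}
\item each compact subset of $M\setminus\U$ misses $Y_\lambda$ for small $\lambda$, and
\item in a fixed Weinstein neighborhood of an open set $V\subset\U$ we have $Y_\lambda=j^1(\epsilon_\lambda\kappa)$ for small $\lambda$, where $0<\epsilon_\lambda\to0$ and $\kappa:V\to\R$ has a regular zero.
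\end{enumerate}
Then $Y_\lambda$ is loose in $M\setminus\U$ for small $\lambda$.
\end{lemma}

\begin{proof}
We first work in the model of \S\ref{Sec:HP}. The front of $\gamma$ is a graph $q=\phi(z)$ over the $z$-axis. Let $\gamma_s$ be the translate with front $q=\phi(z)+s$, where $s>0$. Consider the fronts $q=\phi(z)+\sigma(z)$, where $\sigma>0$ varies slowly, is constant near the zigzag, and equals $s$ at infinity. They define Legendrians which are disjoint from $\gamma$ and isotopic to $\gamma_s$ in $\R^3\setminus\gamma$. When $\sigma$ is large near the zigzag, the zigzag lies in a box missing $\gamma$. So $\gamma_s$ is stabilized in $\R^3\setminus\gamma$. As the factor $T^*\R^{n-1}$ is unbounded, $L_s=\gamma_s\times\R^{n-1}$ has a loose chart $U_0\subset\R^{2n+1}\setminus L$.

Let $\nu$ be a Weinstein neighborhood of $L$ of constant width, translation invariant at infinity. Fix $s$ so small that $L_s=j^1\kappa_0$ lies in the neighborhood of half the width. To first order in $s$ we have $\kappa_0=-sp|_\gamma$. So for small $s$, and after reparametrizing $\gamma$, the function $\kappa_0$ is a positive multiple of $1-\tau^2$. Choose a compactly supported $\chi:L\to[0,1]$ with small gradient which equals $1$ near the projection of $U_0\cap\nu$. Let $R\subset\R^{2n+1}$ be a compact box whose interior contains $U_0$ and the part of $\nu$ over the support of $\chi$, and for which $\delta=R\cap L$ is a disk.

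Since $\U$ is loose, $(R,\delta)$ embeds in $(M,\U)$ with $R\cap\U=\delta$. We adjust this embedding. Near the zero of $\kappa$ there are coordinates on $V$ in which $\kappa=v_2-v_1^2$. Where $v_2>0$ we have $\kappa=v_2(1-\tau^2)$ with $\tau=v_1/\sqrt{v_2}$. So there are embeddings $\delta\to V$, of either orientation, under which $\kappa$ is a positive multiple of $\kappa_0$. Isotopies of disks in $\U$ extend to contact isotopies preserving $\U$, and Weinstein neighborhoods are unique up to isotopy. We may therefore assume that $\delta\subset V$ is embedded in this way, and that the two $1$-jet coordinate systems agree near $\delta$.

By (1) and (2), for small $\lambda$ the only part of $Y_\lambda$ in $R$ is the graph $j^1(\epsilon_\lambda\kappa)$. The functions
\[
(1-\theta\chi)\,\epsilon_\lambda\kappa+\theta\chi\,\kappa_0,\qquad\theta\in[0,1],
\]
are positive multiples of $\kappa_0$ on $\delta$. Thus their zeros are regular, and their $1$-jets miss the zero section. These $1$-jets lie in $\nu$, so they define an isotopy of $Y_\lambda$ in $M\setminus\U$. At $\theta=1$ the Legendrian meets $U_0$ exactly in $U_0\cap L_s$, and so it is loose.
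\end{proof}

\subsection{Stabilized divisors are loose}

\begin{prop}\label{Prop:Loose}
If $\Gamma$ is stabilized in $M$, then it is loose in $M$.
\end{prop}

\begin{proof}
Let $H$, $\Gamma^+$, and $\U$ be as in \S\ref{Sec:Handles}. We will place a standard half-disk near the center of $H$ and show that the Liouville flow stretches it into a push-off of $\U$.

\emph{Step 1: A half-disk in the model.} Write $x=(x',x_n)$ and $y=(y',y_n)$. On the transversal $T=\{w=0,\ y_n=1\}$ we have $\beta=d\zeta-P\,dQ$, where
\[
Q=y',\qquad P=-x',\qquad\zeta=\tfrac12\,x\cdot y.
\]
Extend $Q,P,\zeta$ over $\{y_n>0\}$ invariantly under $X$ and $\partial_w$, and let $s$ be the flow time of $X$ from $\{y_n=1\}$. Put $r_0=1/10$ and $\tau_0=\sqrt{1-r_0^2}$. The coordinates
\[
q=(Q,-s),\qquad p=(P,e^{-s}w),\qquad z=\zeta+e^{-s}w+\tfrac23\tau_0^3
\]
satisfy $e^{-s}(dw+\beta)=dz-p\,dq$. They identify $\{y_n>0\}$ with $\R^{2n+1}$, $T$ with $\Gs$, and $\{w=0\}$ with $\{p_n=0\}$, on which $X=-\partial_{q_n}$.

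Let $D=L_g^+$ with $g=1-|Q|^2-\chi(q_n)$, where $\chi$ is even and convex, vanishes near $0$, and equals $q_n^2$ for $|q_n|\geq1/2$. Interpolating $\chi$ with $q_n^2$ shows that $D$ is a standard half-disk for $T$, with a divisor chart whose image is $\B$. Near its boundary $\mu$ it lies in $\{w=0\}$ and is tangent to $X$. Hence the union $\widetilde D$ of $D$ with the forward trajectories of $\mu$ is a smooth Legendrian.

\emph{Step 2: $\widetilde D$ as a graph over the cocore.} On $\mu$ we have $\tau^2+r^2=1$, where $r=|Q|$, and
\[
x'=2\tau Q,\qquad\zeta=\tfrac23(\tau^3-\tau_0^3),\qquad x_n=2\zeta+P\cdot Q=\tfrac43(\tau^3-\tau_0^3)-2\tau r^2.
\]
Consider the function $\Phi=x_n+r_0|x'|$ on $\mu$. For $\tau\leq0$, the bound $2|\tau|r\leq1$ gives $\Phi\leq-\frac43\tau_0^3+1+r_0<0$. For $\tau>0$,
\[
\Phi=\tfrac43(\tau^3-\tau_0^3)+2\tau r(r_0-r),
\]
and both terms have the sign of $\tau-\tau_0$, or vanish. So $\Phi$ vanishes exactly on $\{\tau=\tau_0\}$, and does so transversely. There $x'=2\tau_0Q$ runs once over a sphere of positive radius. It follows that $x\neq0$ on $\mu$, and that $x/|x|:\mu\to S^{n-1}$ has a regular value with a single preimage, at which $\zeta=0$.

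Write $dw+\beta=d(w+\frac32x\cdot y)-y\,dx$. This exhibits the model as the $1$-jet space of $\{w=0,y=0\}$. The flow of $X$ dilates $x$. Therefore, for large $|x|$ in a thin cone around the regular value, $\widetilde D$ consists of a single graph $j^1\kappa$. Here $\kappa=\frac32x\cdot y$ is homogeneous of degree $2/3$ as a function of $x$. It vanishes on the central ray of the cone, and these zeros are regular since $d\kappa=y\neq0$.

\emph{Step 3: Shrinking into the handle.} Apply the contact dilation $(w,x,y)\mapsto(\lambda^2w,\lambda x,\lambda y)$ to the objects above, and mark their images with a subscript $\lambda$. For small $\lambda$ the chart $\B_\lambda$ lies in the given neighborhood of the center of $H$. The set $T_\lambda\cap\B_\lambda$ meets each trajectory of $X$ at most once, and these trajectories come from $\partial^-H$. So sliding $\partial^-H$ along $X$ gives a contact isotopy from $\Gamma$ to a divisor $\Gamma_\lambda$ which contains $T_\lambda\cap\B_\lambda$. The set $\B_\lambda\cap\{w=0\}$ consists of trajectory segments through $T_\lambda\cap\B_\lambda$, so $\Gamma_\lambda$ has no other points in $\B_\lambda$. Thus $D_\lambda$ is a standard half-disk for $\Gamma_\lambda$. Let $H_\lambda$ be the part of $H$ between $\Gamma_\lambda$ and $\Gamma^+$.

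Let $Y_\lambda$ be the part of $\widetilde D_\lambda$ before it reaches $\Gamma^+$. It misses $\U$ and converges to a subset of $\U$ as $\lambda\to0$. Over a fixed open subset of $\U$ it is $j^1(\lambda^{4/3}\kappa)$, where $\kappa$ has a regular zero. Lemma \ref{Lem:Pushoff}, applied in $M\setminus\Gamma^+$, gives a small $\lambda$ and a loose chart $U$ for $Y_\lambda$ which misses $\Gamma^+\cup\U$.

Finally choose a compression $\psi$ of $H_\lambda$ with $\psi(H_\lambda)\cap U=\emptyset$. We take its Hamiltonian $\rho w$ to be supported so close to $H_\lambda$ that it vanishes on $Y_\lambda$. Then $\psi$ preserves $Y_\lambda$. We have $Y_\lambda\subset\psi(D_\lambda)\cup\psi(H_\lambda)$ and $\psi(\Gamma_\lambda)\subset\Gamma^+\cup\psi(H_\lambda)$. So $U$ is a loose chart for the standard half-disk $\psi(D_\lambda)$ in the complement of $\psi(\Gamma_\lambda)$, a divisor isotopic to $\Gamma$.
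\end{proof}

\subsection{Local stabilization and absorption}\label{Sec:Local}

We fix one stabilization of $\Gs$ supported in $\Int\B$. Choose an ambient handle $H\subset\Int\B$ with $H\cap\Gs=\partial^-H$. As in \cite[\S 3.5, \S 6.5]{Av}, it is obtained by thickening a Legendrian disk with boundary on $\Gs$. Let $\Gamma^+$ be the surgered divisor and $\U$ the cocore. Choose a small closed ball $B_0\subset\Int\B\setminus\Gamma^+$ and a formal Legendrian isotopy of $\U$, supported in $\Int B_0$, which ends at a loose disk \cite{EES,Mu}. By Lemma \ref{Lem:Cover} it is induced by formal contactomorphisms $g_\sigma$ supported in $B_0$, with $g_0=\Id$ and $g_1$ genuine near $\Gamma^+\cup\U$. Let $\psi$ be a compression such that $g_1$ is genuine near $\psi(H)$.

For an isocontact embedding $f$ and a divisor chart $\varphi$ of its image, define the isocontact embedding
\[
S_\varphi f=(\varphi\, g_1\psi\,\varphi^{-1})\circ f.
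\]
The same formula applies to a formal $f$ which is genuine over the chart. The image of $S_\varphi f$ is the anti-surgery along the handle $\varphi g_1\psi(H)$, whose cocore is loose. So it is stabilized in $\varphi(\Int\B)$, and hence loose there by Proposition \ref{Prop:Loose}. The path $g_\sigma$ shows that $S_\varphi f$ is formally isotopic to $f$.

Applied to an arbitrary ambient handle attached to a divisor, this construction is Avdek's \emph{stabilization} of that divisor \cite[\S 3.4]{Av}, with its natural parametrization.

\begin{lemma}\label{Lem:Absorb}
Let $f$ be an isocontact embedding whose image $\Gamma$ is connected and loose in $M$. For every divisor chart $\varphi$, the embeddings $f$ and $S_\varphi f$ differ by a compactly supported contact isotopy of $M$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lem:Charts}(1) the isotopy class of $S_\varphi f$ is independent of $\varphi$. So assume that $\varphi(\B)$ misses the divisor chart and the loose chart of some loose standard half-disk, and omit $\varphi$ from the notation. The set $\Gamma^+\setminus\partial\U$ is diffeomorphic to the complement in $\Gamma$ of a sphere of codimension $n\geq2$, and so is connected. Apply Lemma \ref{Lem:Boundary} to $\Gamma^+$ and $K=\U\cup B_0$. We get a loose chart for $\U$ in $M\setminus(\Gamma^+\cup B_0)$, where all the $g_\sigma$ are the identity.

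By Lemma \ref{Lem:Extend} with $m=1$, the path $g_\sigma$ is homotopic relative to its endpoints to a path $g'_\sigma$ which is genuine near $\Gamma^+\cup\U$. Choose a further compression $\psi'$ such that every $g'_\sigma$ is genuine near $\psi\psi'(H)$. Since $\psi'$ is the end of a flow mapping $H$ into itself, $g_1\psi f$ is isotopic to $g_1\psi\psi'f$ through isocontact embeddings. The path $g'_\sigma\psi\psi'f$ joins the latter to $\psi\psi'f$, which is isotopic to $f$.
\end{proof}

\section{Transport along an isotopy of divisors}\label{Sec:Transport}

Throughout this section $h:N'\to N$ is a formal contactomorphism of noncompact $(2n+1)$-manifolds. It is genuine outside of a compact set and near a compact Legendrian $\Lambda\subset N'$ without boundary. A divisor in $N'$ is \emph{loose at infinity} if it is loose in the complement of every compact set.

\begin{prop}\label{Prop:Transport}
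Let $\Gamma_{t,s}\subset N'$, $(t,s)\in\D^k\times[0,1]$, be a family of connected divisors which are loose at infinity. Suppose that
\begin{enumerate}
\item $h$ is genuine near every $\Gamma_{t,0}$,
\item every $\Gamma_{t,1}$ is disjoint from $\Lambda$, and
\item $\Gamma_{t,s}$ is independent of $s$ for $t$ near $\partial\D^k$.
\end{enumerate}
Then the constant family $h$ is homotopic, relative to $\partial\D^k$ and to a neighborhood of $\Lambda$, to a family $h_t$ such that $h_t$ is genuine near $\Gamma_{t,1}$.
\end{prop}

For a closed set $K\subset N'$, let $\G(K)$ be the space of formal contactomorphisms which are genuine near $K$, and which equal $h$ near $\Lambda$ and outside of a compact set. Families in $\G(K)$ are understood with the conventions of \S\ref{Sec:Pre}. An inclusion $\G(K')\subset\G(K)$ is a \emph{weak equivalence} if, for all $m\geq0$, every $\D^m$-family in $\G(K)$ with boundary in $\G(K')$ can be deformed into $\G(K')$ with its boundary staying in $\G(K')$.

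\subsection{Cutting an isotopy into slides}

A \emph{box} on a divisor $\Gamma$ is an embedded hypersurface
\[
E\cong\{x\in\R^{2n-1}:|x|<2\}\times(-2,2)_r
\]
such that $E\cap\Gamma=\{r=0\}$, and such that the characteristic foliation of $E$ is nonsingular and spanned by $\partial_r$. Its \emph{core} is $A=\{|x|\leq1,\ |r|\leq1\}$. Let $\pi:E\to\Gamma$ be the projection along the leaves.

\begin{lemma}\label{Lem:Boxes}
There are finitely many families of divisors
\[
\Gamma_{t,0}=\Gamma^0_t,\ \Gamma^1_t,\ \dots,\ \Gamma^\ell_t=\Gamma_{t,1},
\]
all agreeing outside of a compact set, and families of boxes $E^i_t$ on $\Gamma^i_t$ whose cores satisfy $\Gamma^{i+1}_t\subset\Gamma^i_t\cup A^i_t$. For $t$ near $\partial\D^k$ the divisor $\Gamma^i_t$ is independent of $i$.
\end{lemma}

\begin{proof}
Parametrize the divisors by one manifold. Cover the compact region where they move by finitely many balls, and take a subordinate partition of unity. Choose a family of tubular neighborhoods, and trivialize the normal bundles over the balls. For $s'$ close to $s$, the divisor $\Gamma_{t,s'}$ is the graph over $\Gamma_{t,s}$ of a $C^\infty$-small section $\sum_j u_jv_j$. Here $v_j$ is one of the trivializing sections, and $u_j$ is supported in a fixed compact subset of the corresponding ball. The graphs of the partial sums are divisors.

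Two consecutive graphs differ only over one ball, where both lie in the hypersurface swept out by translating the first along $v_j$. If a hypersurface contains a divisor, then along that divisor its characteristic foliation is nonsingular and transverse to the divisor. So the flow of this foliation defines a box on the first graph. By compactness the height of the box can be chosen independently of $t,s,s'$, and then its core contains the moving part of the second graph once $|s'-s|$ is small enough. Subdivide $[0,1]$ accordingly.
\end{proof}

Call a leaf of a box $E$ \emph{bad} if it contains two points of $\Lambda$, or a point where $\Lambda$ is tangent to $E$.

\begin{lemma}\label{Lem:Generic}
After applying a generic family $\phi_t$ of small contactomorphisms supported near $\Lambda$ to all divisors and boxes, every $E^i_t$ has at most $k$ bad leaves.
\end{lemma}

\begin{proof}
Equivalently we perturb $\Lambda$ to $j^1u_t$ for a generic small function $u$ on $\D^k\times\Lambda$. The hyperplane $\xi\cap TE$ in $\xi$ is the symplectic orthogonal of $\partial_r$. Hence at a point of $\Lambda\cap E$,
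\begin{equation}\label{Eq:Tangent}
T\Lambda\subset TE\iff\partial_r\in T\Lambda.
\end{equation}
So a tangency is a condition of codimension $n+1$ on the $2$-jet of $u_t$ at one point. Lying on a common leaf is a condition of codimension $2n+1$ on the $1$-jets at two distinct points. In both cases the codimension exceeds by one the dimension of the space of points involved. Different leaves involve different points. By multijet transversality with $k$ parameters, $k+1$ of these conditions never hold for the same $t$.
\end{proof}

\subsection{A single slide}

\begin{lemma}\label{Lem:OneBox}
Let $\Gamma$ be connected and loose at infinity, and let $A$ be the core of a box $E$ on $\Gamma$ with finitely many bad leaves. Then $\G(\Gamma\cup A)\subset\G(\Gamma)$ is a weak equivalence.
\end{lemma}

\begin{proof}
Away from the bad leaves, $\Lambda\cap E$ is an $(n-1)$-manifold. A family which is genuine near $A$ is also genuine near slightly larger cores. So by Sard's theorem we may assume that the faces and corners of $A$ are transverse to this manifold. Define the \emph{shadow} of $\Lambda$ to be the compact set
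\[
Z=\{(x,\sigma r)\ :\ (x,r)\in\Lambda\cap A,\ \sigma\in[0,1]\}.
\]
We treat the two inclusions $\G(\Gamma\cup A)\subset\G(\Gamma\cup Z)\subset\G(\Gamma)$ in turn.

\emph{Step 1: From the shadow to the box.} Consider a family $h_u$ in $\G(\Gamma\cup Z)$. It is genuine on an open set $W\supset\Gamma\cup Z\cup\Lambda$. The set
\[
W'=\{(x,r)\in A\ :\ (x,\sigma r)\in W\text{ for all }\sigma\in[0,1]\}
\]
is a neighborhood of $(\Gamma\cup Z)\cap A$ in $A$, and $\Lambda\cap A\subset Z$. Choose $\rho\geq0$ on $A$ which vanishes near $(\Gamma\cup Z)\cap A$ and is positive on $A\setminus W'$. The flow of $-\rho\, r\,\partial_r$ maps $A$ into itself, and eventually into $W'$.

Let $e$ be a defining function of $E$. Its contact vector field spans the characteristic line along $E$, and multiplying $e$ by a function multiplies this vector field along $E$ by the same function. So $-\rho\,r\,\partial_r$ extends to a compactly supported contact vector field which vanishes near $\Gamma\cup Z\cup\Lambda$. Let $\psi_\theta$ be its flow. The homotopy $h_u\circ\psi_\theta$ stays in $\G(\Gamma\cup Z)$, keeps elements of $\G(\Gamma\cup A)$ in that space, and ends in $\G(\Gamma\cup A)$ for large $\theta$.

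\emph{Step 2: Stratifying the shadow.} Let $C$ be the part of $\Lambda\cap A$ off the bad leaves. It is an $(n-1)$-manifold with corners. By \eqref{Eq:Tangent} and the definition of bad leaves, $\pi|_C$ is an injective immersion. It is proper over the complement of the finitely many points under the bad leaves, and so it is an embedding. Its image is Legendrian in $\Gamma$, because the flow of $\partial_r$ preserves $\xi\cap TE$. For the same reason, the open segments from $\pi(c)$ to $c$ sweep out an isotropic submanifold as $c$ runs over a stratum of $C\setminus\Gamma$. These segments miss $\Lambda\cup\Gamma$.

Starting from $\Gamma\cup\Lambda$, add successively
\begin{enumerate}
\item the part of $Z$ in the bad leaves,
\item the segments ending on the corners of $C$,
\item the segments ending on the faces of $C$, and
\item the segments ending in the interior of $C$.
\end{enumerate}
At each stage we have a closed set, and the new points form an isotropic submanifold, properly embedded in the complement of the previous stage. The dimensions are $1$, $n-2$, $n-1$, and $n$, and the final set is $\Gamma\cup\Lambda\cup Z$.

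\emph{Step 3: From the divisor to the shadow.} Let $h_u$ be a $\D^m$-family in $\G(\Gamma)$ with boundary in $\G(\Gamma\cup Z)$. Since $n\geq2$, the first three strata are subcritical. Lemma \ref{Lem:Extend} makes the family genuine near them, one after another.

The family now fails to be genuine only on a compact part of the Legendrian stratum, and so on finitely many of its components. Add all other components to the closed set $K$ near which the family is genuine. We treat the remaining ones in turn, adding each to $K$ when it is done. Let $S$ be one of them, and let $W\supset K$ be an open set with compact complement on which the current family is genuine. By Lemma \ref{Lem:Extend}, it is enough to find a loose chart for $S$ in $W\setminus K$.

Choose a segment of $S$, from $\pi(c)$ to $c$. Its leaf meets $\Lambda$ only in $c\notin\Gamma$. So near $\pi(c)$ the set $Z\cup\Lambda$ is a Legendrian with boundary on $\Gamma$, whose interior lies in $S$.

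Next, $\Gamma\setminus(Z\cup\Lambda)$ is connected. Indeed $\Gamma\cap Z$ consists of $\pi(C)$ and finitely many points. The set $\Gamma\cap\Lambda$ is locally contained in a hypersurface of $\Lambda$, as $T\Gamma$ contains no Legendrian plane. So we are removing a closed set of dimension at most $n-1\leq\dim\Gamma-2$.

Finally, $\Gamma\setminus(Z\cup\Lambda)$ is loose in $W\setminus(Z\cup\Lambda)$, because $\Gamma$ is loose at infinity. Lemma \ref{Lem:Boundary}, applied in $W$, gives a loose chart in $W\setminus\Gamma$ which meets $Z\cup\Lambda$ only in $S$. This is the required chart.
\end{proof}

\subsection{Patching over the parameter space}

The shadows may change their topology as $t$ varies. The following standard microfibration argument, cf. \cite{Gr,We}, makes it unnecessary to follow them.

\begin{lemma}\label{Lem:Patch}
Let $\Gamma_t$, $t\in\D^k$, be a family of divisors with cores of boxes $A_t$, such that every $\G(\Gamma_t\cup A_t)\subset\G(\Gamma_t)$ is a weak equivalence. Then any family $h_t\in\G(\Gamma_t)$ is homotopic, through such families, to a family $h'_t\in\G(\Gamma_t\cup A_t)$.
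\end{lemma}

\begin{proof}
Consider in general weak equivalences $\Y'_t\subset\Y_t$, $t\in[0,1]$, between subspaces of a fixed space. Assume they are \emph{open in $t$}: a compact family in $\Y_t$, or in $\Y'_t$, lies in the corresponding space for all nearby $t$. We claim that the inclusion between the spaces of sections $t\mapsto y_t$ is a weak equivalence.

Take a $\D^m$-family of sections $y_{t,u}$ which lies in $\Y'_t$ for $u\in\partial\D^m$. For each $t_0$, choose a deformation of $y_{t_0,\ast}$ into $\Y'_{t_0}$ which keeps the boundary there. By openness it also serves for $t$ near $t_0$, once it is preceded by the short path from $y_{t,\ast}$ to $y_{t_0,\ast}$. We obtain such deformations over the intervals of a subdivision of $[0,1]$. At a division point $t_1$ we have two of them. They are homotopic through such deformations, since $\pi_{m+1}(\Y_{t_1},\Y'_{t_1})=0$. By openness this homotopy can be run over a short interval next to $t_1$, which splices the two together. This proves the claim.

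The spaces $\G(\Gamma_t)$ and $\G(\Gamma_t\cup A_t)$ are open in $t$, since being genuine is required on a neighborhood. By compactness the same holds for their spaces of sections over cubes. Identify $\D^k$ with a cube and apply the claim one coordinate at a time.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:Transport}}

Apply Lemma \ref{Lem:Boxes}. Then apply Lemma \ref{Lem:Generic}, with $\phi_t$ supported in a neighborhood of $\Lambda$ on which $h$ is genuine and which misses all of the $\Gamma_{t,1}$. Afterwards we still have $h\in\G(\Gamma^0_t)$ and $\Gamma^\ell_t=\Gamma_{t,1}$.

Suppose inductively that $h$ has been deformed to a family $h_t\in\G(\Gamma^i_t)$. By Lemmas \ref{Lem:OneBox} and \ref{Lem:Patch} it can be deformed, within $\G(\Gamma^i_t)$, into $\G(\Gamma^i_t\cup A^i_t)\subset\G(\Gamma^{i+1}_t)$. Near $\partial\D^k$ we have $\Gamma^{i+1}_t=\Gamma^i_t$, so the deformation can be cut off there and made stationary over $\partial\D^k$. After $\ell$ steps we reach the required family. \qed

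\section{Proofs of the main theorems}\label{Sec:Proofs}

\subsection{The parametric $h$-principle}

We prove Theorem \ref{Thm:Param}. We may assume that $f_t$ is genuine for $t$ near $\partial\D^k$, and all homotopies below are stationary there.

\emph{Step 1: Infinitely many stabilizations.} Choose $o\in f_t^{-1}(O)$ and disjoint divisor charts $\varphi_1,\varphi_2,\dots$ in $O$ which converge to the point $f_t(o)$. Let $f^r_t$ be the result of applying $S_{\varphi_1},\dots,S_{\varphi_r}$ to $f_t$. By Proposition \ref{Prop:Loose} and Lemma \ref{Lem:Absorb}, applied in $O$, there is a contactomorphism $\phi$ supported in $O$ with $f_t^r=\phi\circ f_t$ for all $t$. So it suffices to prove the theorem for $f^r_t$, for one value of $r$.

Let $\dot M=M\setminus\{f_t(o)\}$. Applying all of the $S_{\varphi_j}$ gives a family of proper formal embeddings
\[
f^\infty_t:\Gamma\setminus\{o\}\to\dot M
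\]
whose images are loose at infinity. A compactly supported homotopy of $f_t^\infty$ does not affect or enter the charts $\varphi_j$ with $j>r$, for some $r$. It therefore determines a homotopy of $f^r_t$. So it suffices to make $f^\infty_t$ genuine.

\emph{Step 2: Two overtwisted manifolds.} Choose disjoint closed Darboux balls $B,\Omega\subset O$ which miss the divisor and the charts $\varphi_j$. All of the $f_t^\infty$ avoid them.

Let $Y$ be the contact anti-surgery, or $(+1)$-surgery, on a loose Legendrian sphere $\Lambda_0$ in the standard $S^{2n+1}$. It is overtwisted by \cite[Theorem 1.1]{CMP}. There is a Weinstein cobordism from $Y$ to $S^{2n+1}$ with one handle, attached along a Legendrian sphere $\Lambda\subset Y$. Its Liouville flow identifies $Y\setminus\Lambda$ with $S^{2n+1}\setminus\Lambda_0$. Form the contact connected sum $N=\dot M\#Y$ inside of $B$, using a Darboux ball in $Y$ which misses $\Lambda$ and an overtwisted disk. Thus $N$ is obtained from $\dot M$ by replacing $B$ with an overtwisted region $B_*\supset\Lambda$. Since $\dot M\#S^{2n+1}=\dot M$, there is a contact embedding
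\begin{equation}\label{Eq:Back}
N\setminus\Lambda\hookrightarrow\dot M
\end{equation}
which is the identity outside of $B_*$.

Let $N'$ be obtained from $N$ by replacing the contact structure in $\Int\Omega$ with an overtwisted one, homotopic to it as an almost contact structure relative to the boundary \cite{BEM}. Fix an overtwisted disk $\Delta\subset\Int\Omega$ in $N'$. The homotopy of almost contact structures makes the identity map into a formal contactomorphism $h:N'\to N$ which is genuine outside of $\Omega$.

\emph{Step 3: Three applications of (H3).} View the $f^\infty_t$ as formal embeddings into $N'$.
\begin{enumerate}
\item In $N'\setminus\Omega$, using an overtwisted disk in $B_*$, deform $f_t^\infty$ to a genuine family $a_t$.
\item In $N'\setminus B_*$, using $\Delta$, deform $f^\infty_t$ to a genuine family $b_t$.
\item Both deformations avoid $\Delta$. So in $N'$, using $\Delta$ and $k+1$ parameters, we find a genuine family $c_{t,s}$ with $c_{t,0}=a_t$ and $c_{t,1}=b_t$, which is independent of $s$ for $t$ near $\partial\D^k$.
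\end{enumerate}

\emph{Step 4: Returning to $M$.} The images of the $c_{t,s}$ are connected and loose at infinity. The map $h$ is genuine near $\Lambda$ and near the images of the $a_t$, and the images of the $b_t$ miss $\Lambda$. So Proposition \ref{Prop:Transport} deforms $h$, relative to $\partial\D^k$ and to $\Lambda$, to a family $h_t$ for which $h_t\circ b_t$ is genuine. We now have homotopies of formal embeddings
\[
f_t^\infty=h\circ f_t^\infty\ \sim\ h\circ b_t\ \sim\ h_t\circ b_t,
\]
relative to $\partial\D^k$. The first avoids $B_*$. The second avoids $\Lambda$, because $b_t$ does and the diffeomorphisms involved are the identity on $\Lambda$. Composing with \eqref{Eq:Back} gives the required homotopy in $\dot M$. \qed

\subsection{The classification}

We prove Theorem \ref{Thm:Main}. Let $f_t$, $t\in[0,1]$, be a formal isotopy between stabilized isocontact embeddings. By Lemma \ref{Lem:Cover}, $f_t=g_t\circ f_0$ for formal contactomorphisms $g_t$ with $g_0=\Id$ and $g_1$ genuine near $f_0(\Gamma)$. Fix a point of $f_0(\Gamma)$. By Lemma \ref{Lem:Extend} with $S$ equal to this point, we may assume that every $g_t$ is genuine near it. After composing with a contact isotopy, which does not change the isotopy class of $f_1$, every $g_t$ is the identity near it.

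Let $\varphi$ be a small divisor chart at this point. The path $S_\varphi f_t$ satisfies the hypotheses of Theorem \ref{Thm:Param} with $O=\varphi(\Int\B)$. So $S_\varphi f_0$ and $S_\varphi f_1$ are isotopic through isocontact embeddings. By Proposition \ref{Prop:Loose} and Lemma \ref{Lem:Absorb} they are isotopic to $f_0$ and $f_1$ respectively. The converse is trivial.

For the last statement, every formal class contains a genuine embedding $f$ by \cite{CPP}, or by the case $k=0$ of Theorem \ref{Thm:Param} after making the formal embedding genuine near a point and stabilizing it there. The class then contains the stabilized embedding $S_\varphi f$. \qed

\subsection{Characterizations and consequences}

In Theorem \ref{Thm:Char}, (1) implies (2) by Proposition \ref{Prop:Loose}, and (2) implies (1) by Lemma \ref{Lem:Absorb}. As noted in \S\ref{Sec:Local}, each stabilization of $\Gamma$ is stabilized and formally isotopic to $\Gamma$. So by Theorem \ref{Thm:Main}, a stabilized $\Gamma$ is isotopic to each of them. Conversely a divisor isotopic to one of its stabilizations is stabilized. This proves Theorem \ref{Thm:Char}, and the same observation proves Corollary \ref{Cor:Main}(1).

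For Corollary \ref{Cor:Main}(2), a smooth isotopy of $\Gamma$ into an open set $V$ lifts to a formal isotopy. By Theorem \ref{Thm:Main} applied in $V$, its endpoint is formally isotopic to a stabilized embedding in $V$. By Theorem \ref{Thm:Main} applied in $M$, this embedding is contact isotopic to $\Gamma$.

For Corollary \ref{Cor:Main}(3), suppose that $M$ is overtwisted and $\Gamma$ is stabilized. By \cite{BEM} there is a smooth closed ball in $M$ with overtwisted interior. We can smoothly isotope $\Gamma$ off this ball, and so by (2) we can do so by a contact isotopy. Hence $M\setminus\Gamma$ is overtwisted. Conversely, if $M\setminus\Gamma$ contains an overtwisted disk, then (H3) makes $\Gamma$ contact isotopic to a local stabilization performed away from that disk. \qed

\end{document}
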